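# The critical Ising field is Markov and determines its interfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** The critical planar Ising model has two classical scaling limits: the magnetization field $\Phi$, and the nested $\mathrm{CLE}_3$ of spin interfaces. We prove that $\Phi$ is a Markov field in the sense of Nelson, for all open sets, bounded or not. We also prove that the $\mathrm{CLE}_3$ is a local measurable function of $\Phi$, which solves an open problem of Cahen, Garban and Sepúlveda. Both results come from a lattice theorem: conditioning the critical model on noisy observations of its spins, with small signal-to-noise ratio $s$, gives it a finite correlation length $O(s^{-4/7})$.

## 1. Introduction

Let $\Omega$ be either a Jordan domain with $+$ boundary conditions, discretized as in [BH], or the whole plane. Consider the critical Ising model of mesh $\delta$ in $\Omega$, where the spin $\sigma_x$, $x\in\mathbb Z^2$, sits at the point $\delta x$. Let $\Phi_\delta$ be the function equal to $\delta^{-1/8}\sigma_x$ on the cell $\delta x+[0,\delta)^2$. In a Jordan domain, let $\Gamma_\delta$ be the collection of leftmost interface loops of [BH], oriented with $+$ on their left.

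### Previous results

Benoist and Hongler [BH] proved that $\Gamma_\delta$ converges to a nested $\mathrm{CLE}_3$, denoted $\Gamma$. Camia, Garban and Newman [CGN] proved that $\Phi_\delta$ converges to a conformally covariant random distribution $\Phi$; see also [CHI]. Both limits are functions of the coloured $\mathrm{CLE}_{16/3}$ [CGN, MSW, KL], so the convergence is joint. Our proofs apply to any subsequential joint limit.

Cahen, Garban and Sepúlveda [CGS] recently proved that $\Phi$ is a measurable function of $\Gamma$. They conjecture the converse (their Open Problem 1), and note that it corresponds to the hard direction in the analogous theory for the Gaussian free field. The converse is not a formality. For Bernoulli percolation, the field and the loops become independent in the limit [BKS].

A more basic question is whether $\Phi$ inherits the defining property of the Ising model, the spatial Markov property. Conditional independence does not pass to weak limits. The lattice spins on a curve separate its two sides, but $\Phi$ might have forgotten the information that does so. The Markov properties of $\Phi$ that I know of condition on auxiliary random loops (see [CGS, AHL]). I know of no earlier proof of a Markov property for $\Phi$ itself.

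### New results

For open $U\subset\Omega$, let $\mathcal F(U)$ be the completed $\sigma$-algebra generated by $\Phi(\varphi)$, $\varphi\in C_c^\infty(U)$. For closed $K$, let $\mathcal F(K)=\bigcap_{V\supset K\text{ open}}\mathcal F(V)$. In the next theorem, closures and boundaries are relative to $\Omega$.

**Theorem 1 (Markov property).** *For every open $U\subset\Omega$, the $\sigma$-algebras $\mathcal F(\overline U)$ and $\mathcal F(\Omega\setminus U)$ are conditionally independent given $\mathcal F(\partial U)$.*

*Moreover, let $f_{1,\delta},f_{2,\delta}\in[-1,1]$ be arbitrary functions of the lattice spins in fixed compact subsets of $U$ and of $\Omega\setminus\overline U$, respectively. Every subsequential limit $(f_1,f_2,\Phi)$ of $(f_{1,\delta},f_{2,\delta},\Phi_\delta)$ satisfies*
$$\operatorname{Cov}(f_1,f_2\mid\mathcal F(V))=0\qquad\text{for every open }V\supset\partial U.\tag{1}$$

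The first statement is Nelson's Markov property [Nel], in its global form: $U$ may be a half-plane, for example. The second says that no lattice observable carries long-range information that $\Phi$ misses.

**Theorem 2 (the field determines the loops).** *Let $\Omega$ be a Jordan domain. Then $\Gamma$ is a measurable function of $\Phi$. More precisely, for every open $U\subset\Omega$, the family of oriented arcs of $\Gamma$ contained in $U$ is $\mathcal F(U)$-measurable.*

Together with [CGS], this shows that $\Phi$ and $\Gamma$ generate the same $\sigma$-algebra.

To state the lattice result, put $\Lambda_n=[-n,n]^2\cap\mathbb Z^2$ and $\Lambda_n(x)=x+\Lambda_n$. For finite $\Lambda$, let $\partial\Lambda$ be its outer vertex boundary. Given a boundary condition $\xi\in\{\pm1\}^{\partial\Lambda}$ and a field $h\in\mathbb R^\Lambda$, let
$$\mu^\xi_{\Lambda,h}(\sigma)\propto\exp\Big(\beta\sum_{xy}\sigma_x\sigma_y+\sum_xh_x\sigma_x\Big),\qquad\beta=\beta_c,$$
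where the first sum is over edges meeting $\Lambda$. We omit $h$ when it is zero.

Sample $\sigma\sim\mu^\xi_\Lambda$ and observe
$$Y_x=s\sigma_x+\sqrt s\,g_x,\qquad x\in\Lambda,\tag{2}$$
with independent standard Gaussians $g_x$. We call the law of $(\sigma,Y)$ *planted*, and write $\mathbf E^\xi$ for its expectation. By Bayes' formula, the law of $\sigma$ given $Y$ is $\mu^\xi_{\Lambda,Y}$.

**Theorem 3 (finite correlation length).** *There are $s_0,c,C>0$ such that for all $0<s\le s_0$, all $n\ge1$ and all $\xi$,*
$$\mathbf E^\xi\Big[\max_{\zeta,\zeta'}\big\|\mu^\zeta_{\Lambda_{2n},Y}-\mu^{\zeta'}_{\Lambda_{2n},Y}\big\|_{\Lambda_n}\Big]\le C\exp(-c\,s^{4/7}n),$$
*where $\|\cdot\|_A$ is the total variation distance between the marginals on $A$.*

This has a consequence for renormalization. In the plane, let $X_t=\Phi+t^{-1/2}W$, where $W$ is an independent white noise. By scale covariance, the law of $X_t$ is a fixed point of the coarse-graining maps
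$$X\mapsto\lambda^{1/8}X(\lambda\,\cdot)+\big((1-\lambda^{-7/4})/t\big)^{1/2}W',\qquad\lambda>1,$$
with $W'$ a fresh white noise. These maps form a rescaled Polchinski flow (see [BBD]). The fixed point is exponentially quasi-local in the following sense.

**Corollary 4.** *If $|f|\le1$ and $f$ is $\mathcal F((-r,r)^2)$-measurable, then*
$$\mathbb E\Big[\big(\mathbb E[f\mid X_t]-\mathbb E[f\mid X_t|_{(-3r,3r)^2}]\big)^2\Big]\le C\exp(-c\,t^{4/7}r).$$

### Method and credits

We replace conditioning on $\Phi$ by conditioning on the observations (2). This is Eldan's stochastic localization [E]. The conditioned model is again a nearest-neighbour ferromagnet. At the same time, the observations reveal nothing at the lattice scale, so the conditioning commutes with the scaling limit. The second-moment computation behind this is in the spirit of [CSZ].

For Theorem 3 we compare two conditionally independent copies, using the cluster swap of [CMR, S, AHP]. We play a bound of Aizenman–Wehr type [AW] against the tortuosity of critical paths [AB]. This strategy is due to Ding and Xia [DX] and Aizenman, Harel and Peled [AHP], for independent random fields. For such fields, Ding, Huang and Xia [DHX] obtained the same near-critical rate as in Theorem 3.

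Our field $Y$ has long-range correlations, so those results do not apply. The planted structure gives two substitutes: a monotonicity in the amount of observation (Lemma 4.1), and the fact that one copy is marginally a pure critical model.

## 2. Results used

Constants $c,C$ are positive and may change from line to line. We write $\mu$ for the infinite-volume measure and $M_A=\sum_{x\in A}\sigma_x$. Lattice paths and circuits are nearest-neighbour.

**(I1) Correlation inequalities.** The measures $\mu^\xi_{\Lambda,h}$ are positively associated, and stochastically increasing in $\xi$ and $h$. Griffiths' inequality gives $|\mu^\xi_\Lambda(\sigma_{x_1}\cdots\sigma_{x_k})|\le\mu^+_\Lambda(\sigma_{x_1}\cdots\sigma_{x_k})$. Under $\mu$ or $\mu^+_\Lambda$, an even correlation is at most the sum over pairings of the products of two-point functions [New].

**(I2) Circuits** [DHN, CDH]. Given any spins outside $\Lambda_{2n}\setminus\Lambda_n$, this annulus contains a $+$ circuit around $\Lambda_n$ with probability at least $c$. The same holds for $-$.

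A standard consequence is mixing:
$$\mu^\xi_{\Lambda_{2n}}(F)\le C\mu^{\xi'}_{\Lambda_{2n}}(F)\quad\text{for all }\xi,\xi'\text{ and all events }F\text{ depending on }\Lambda_n.\tag{3}$$
Indeed, conditioning on the outermost $+$ circuit gives $\mu^-_{\Lambda_{2n}}(F)\ge c\mu^+_{\Lambda_{2n}}(F)$ for increasing $F$. The density of the $\Lambda_n$-marginal of $\mu^\xi_{\Lambda_{2n}}$ with respect to that of $\mu^+_{\Lambda_{2n}}$ is decreasing. Its extreme values are therefore taken at the two constant configurations, and they lie in $[c,1/c]$.

**(I3) Exponents** (see [DHN, CHI]). We have $\mu(\sigma_x\sigma_y)\asymp(1+|x-y|)^{-1/4}$ and $\mu^+_{\Lambda_n}(\sigma_0)\le Cn^{-1/8}$. Surrounding $x$ and $y$ by boxes with $+$ boundary conditions gives
$$\mu^+_\Lambda(\sigma_x\sigma_y)\le C(r_xr_y)^{-1/8},\qquad r_u=1+\min(|x-y|,\operatorname{dist}(u,\partial\Lambda)).\tag{4}$$

**(I4) General RSW theorem** [KT]. Consider a positively associated bond percolation on $\mathbb Z^2$ that is invariant under the lattice symmetries. If a $2n\times8n$ rectangle is crossed the short way with probability at least $p>0$, then it is crossed the long way with probability at least $\psi(p)>0$, where $\psi$ is universal.

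**(I5) Jones' travelling salesman theorem** [J]. Let $T\subset\mathbb C$ be compact and connected. For a dyadic square $S$ of side $r(S)$, let $b_T(S)r(S)$ be the width of the thinnest strip containing $T\cap3S$, where $3S$ is the concentric dilate. Then $\sum_Sb_T(S)^2r(S)\le C\operatorname{length}(T)$.

**(I6) The field** [CGN, CHI]. The variables $\Phi_\delta(\varphi)$, $\varphi\in C_c^\infty(\Omega)$, converge jointly in law to the $\Phi(\varphi)$. The functions $G_\delta(z,w)=\mathbb E[\Phi_\delta(z)\Phi_\delta(w)]$ converge pointwise off the diagonal. By (4), they converge in $L^2(V\times V)$ for every $V\Subset\Omega$, and $\mathbb E\,\Phi(\varphi)^2\le C_V\|\varphi\|_2^2$ for $\varphi\in C_c^\infty(V)$.

**(I7) The loops** [BH, Theorem 6 and Remark 7]. Let $d$ be the uniform distance between oriented curves, modulo reparametrization. For loop collections, $d_{\mathcal X}$ is the infimum of those $\eta$ for which there is a partial matching such that matched loops are within distance $\eta$ and unmatched loops have diameter at most $\eta$. Then $\Gamma_\delta\to\Gamma$ in law for $d_{\mathcal X}$.

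The loops of $\Gamma$ are simple, disjoint and contained in $\Omega$, and finitely many exceed any given diameter. For each $\eta>0$, with probability tending to $1$, every leftmost loop of diameter larger than $\eta$ is within $\eta$ of a rightmost loop. A leftmost loop has a $+$ path along its left side, and a rightmost loop has a $-$ path along its right side.

**(I8) Four arms** [KL, Theorem 1.1, with $q=2$, $r=1/2$]. The $\mu$-probability that $\Lambda_n\setminus\Lambda_m$ is crossed by four disjoint paths of alternating signs is $(m/n)^{21/8+o(1)}$ as $n/m\to\infty$. The underlying SLE estimate is from [Wu], with its proof completed in [GNQ]. We use this only for Theorem 2.

## 3. Two copies of the model

Under $P^{\xi,\xi'}_{\Lambda,h}$, let $\sigma\sim\mu^\xi_{\Lambda,h}$ and $\sigma'\sim\mu^{\xi'}_{\Lambda,h}$ be independent, and mark each edge meeting $\Lambda$ independently with probability $1-e^{-4\beta}$. Put
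$$D=\{x\in\Lambda\cup\partial\Lambda:\sigma_x\ne\sigma'_x\}.$$
Let $\omega$ be the graph on $D$ formed by the marked edges $xy$ with $x,y\in D$ and $\sigma_x=\sigma_y$. Let $\omega^+$ be its part where $\sigma=+$. We write $\leftrightarrow$ for connection in $\omega$. To *swap* a cluster of $\omega$ is to exchange $\sigma$ and $\sigma'$ on it.

**Lemma 3.1.** *Given $D$, $\omega$ and the spins off $D$, the values of $\sigma$ on the clusters not meeting $\partial\Lambda$ are independent uniform signs.*

*Proof.* On $D$ we have $\sigma+\sigma'=0$. So the field on $D$, and the edges from $D$ to its complement, do not contribute to the weight. An edge of $\omega$ has weight $e^{2\beta}(1-e^{-4\beta})$. An edge inside $D$ but not in $\omega$ has weight $e^{-2\beta}$, whether or not its endpoints agree. Hence the weight does not depend on the signs of the clusters. ∎

The lemma also holds in infinite volume when $h$ has finite support. Indeed, all clusters are then finite by (I2), and we may apply the lemma in large boxes. It has three consequences.

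**(a)** We have $\|\mu^\xi_{\Lambda,h}-\mu^{\xi'}_{\Lambda,h}\|_A\le P^{\xi,\xi'}_{\Lambda,h}(A\leftrightarrow\partial\Lambda)$. To see this, swap all clusters meeting $A$ when $A\not\leftrightarrow\partial\Lambda$.

**(b)** Under $P^{+,\xi}_{\Lambda,h}$, the set $\mathcal C=\{x:x\leftrightarrow\partial\Lambda\}$ lies in $\omega^+$, and
$$\mu^+_{\Lambda,h}(M_A)-\mu^\xi_{\Lambda,h}(M_A)=2E^{+,\xi}_{\Lambda,h}|\mathcal C\cap A|.$$

**(c)** Suppose both copies have the same law, and $f_i\in[-1,1]$ depends on the spins in $A_i$. Then $|\operatorname{Cov}(f_1,f_2)|\le2P(A_1\leftrightarrow A_2)$. To see this, write the covariance as $E[f_1(\sigma)(f_2(\sigma)-f_2(\sigma'))]$, and swap the clusters meeting $A_2$ when $A_1\not\leftrightarrow A_2$.

The graph $\omega^+$ is an increasing function of $\sigma$, $-\sigma'$ and the marks. So (I1) gives one more property.

**(d)** The law of $\omega^+$ is positively associated, increasing in $\xi$ and decreasing in $\xi'$. Given the spins outside a box $Q\subset\Lambda$, its law on $Q\cup\partial Q$ lies stochastically between those under $P^{-,+}_{Q,h}$ and $P^{+,-}_{Q,h}$.

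**Lemma 3.2.** *There is $a>0$ with the following property. Let $E_\ell$ be the event that $\omega^+$ has a connected subgraph in $\Lambda_{4\ell}$ that has at least $a\ell^{15/8}$ vertices and contains a circuit around $\Lambda_\ell$. Then $P^{-,+}_{\Lambda_{8\ell},0}(E_\ell)\ge2a$ for all $\ell\ge1$.*

*Proof.* By (3), we may take $\sigma,\sigma'$ independent with law $\mu$. Let $B_1=\Lambda_\ell$, $B_2=\Lambda_\ell((6\ell,0))$ and $\Delta_i=\frac12\sum_{x\in B_i}(\sigma_x-\sigma'_x)$. By Lemma 3.1, summing over the clusters $\mathcal K$ of $\omega$,
$$J:=\sum_{\mathcal K}|\mathcal K\cap B_1|\,|\mathcal K\cap B_2|=E[\Delta_1\Delta_2\mid\omega].$$
By (I1) and (I3),
$$EJ\ge c\ell^{15/4},\qquad EJ^2\le\mu(M_{B_1}^4)\le C\ell^{15/2},\qquad E\max_{\mathcal K}|\mathcal K\cap B_2|^2\le E\Delta_2^2\le C\ell^{15/4}.$$
At least $J/\max_{\mathcal K}|\mathcal K\cap B_2|$ vertices of $B_1$ are connected to $B_2$. Apply the Paley–Zygmund and Markov inequalities, and the symmetry between the two copies. We find that the increasing event
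$$F=\{\text{at least }c\ell^{15/8}\text{ vertices of }\Lambda_\ell\text{ are joined in }\omega^+\text{ to the outside of }\Lambda_{4\ell}\}$$
has probability at least $c$.

On $F$, one of four $2\ell\times8\ell$ rectangles is crossed the short way by $\omega^+$. By (I4) and association, with probability at least $c$ there is an $\omega^+$-circuit in $\Lambda_{4\ell}$ around $\Lambda_\ell$. By association again, this event and $F$ occur together with probability at least $c$. Every vertex counted in $F$ is then joined to the circuit inside $\Lambda_{4\ell}$. ∎

**Lemma 3.3.** *Let $\sigma\sim\mu^\xi_{\Lambda_n}$ and $\sigma'\sim\mu^{\xi'}_{\Lambda_n}$ be independent, and let $O=\sum_xa_x\sigma_x\sigma'_x$ with $a_x\in[0,1]$. Then $Ee^{\lambda|O|}\to1$ as $\lambda n^{7/4}\to0$, uniformly in $n,\xi,\xi'$ and $(a_x)$.*

*Proof.* By (4), $v:=\sum_{x,y}\mu^+_{\Lambda_n}(\sigma_x\sigma_y)^2\le Cn^{7/2}$. By (I1) and Cauchy–Schwarz on the sum over pairings,
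$$EO^{2k}\le\sum_{x_1,\dots,x_{2k}}\mu^+_{\Lambda_n}(\sigma_{x_1}\cdots\sigma_{x_{2k}})^2\le\big((2k-1)!!\big)^2v^k\le(2k)!\,v^k.$$
Hence $E\cosh(2\lambda O)\to1$. The claim follows from $e^{|u|}=\cosh u+|\sinh u|$ and $2\sinh^2u=\cosh2u-1$. ∎

## 4. Proof of Theorem 3

We repeatedly use the following consequence of the lattice Markov property.

**(P)** Under a planted law, given the spins outside a family of disjoint, non-adjacent boxes, the restrictions of $(\sigma,Y)$ to these boxes are independent and planted.

### 4.1 The total influence of the boundary

**Lemma 4.1.** *Let $\Lambda=\Lambda_{2n}$ and $M=M_{\Lambda_n}$. For all $s>0$ and all $\xi$,*
$$\mathbf E^\xi\big[\mu^+_{\Lambda,Y}(M)-\mu^\xi_{\Lambda,Y}(M)\big]\le Cn/\sqrt s.$$

*Proof.* Let $Y'=Y\mathbf 1_{\Lambda_n}$. Given $Y'=y'$, the spins have law $\mu^\xi_{\Lambda,y'}$ under $\mathbf E^\xi$, and the larger law $\mu^+_{\Lambda,y'}$ under $\mathbf E^+$. So the remaining observations are stochastically larger under $\mathbf E^+$. Since $y\mapsto\mu^+_{\Lambda,y}(M)$ is increasing,
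$$\mathbf E^\xi[\mu^+_{\Lambda,Y}(M)\mid Y'=y']\le\mathbf E^+[\mu^+_{\Lambda,Y}(M)\mid Y'=y']=\mu^+_{\Lambda,y'}(M).$$

Let $\widehat M=s^{-1}\sum_{x\in\Lambda_n}Y_x$. Under any planted law, $\widehat M-M$ is a centred Gaussian of variance $|\Lambda_n|/s$. In particular $\mathbf E^\xi\mu^\xi_{\Lambda,Y}(M)=\mathbf E^\xi\widehat M$. By (3), the law of $Y'$ under $\mathbf E^\xi$ is at most $C$ times its law under $\mathbf E^+$. The quantity to be bounded is therefore at most
$$\mathbf E^\xi\big[\mu^+_{\Lambda,Y'}(M)-\widehat M\big]\le C\,\mathbf E^+\big|\mathbf E^+[M-\widehat M\mid Y']\big|\le C\sqrt{|\Lambda_n|/s}.\qquad∎$$

### 4.2 Coarse-graining

For $r$ a power of $2$, an *$r$-square* is a set $x+[0,r)^2$ with corner $x\in r\mathbb Z^2$. We identify the $r$-squares with the sites of $\mathbb Z^2$.

**Lemma 4.2.** *There is $\varepsilon_0>0$ such that the following holds. Suppose that sites of $\mathbb Z^2$ are randomly declared bad, and that any $k$ sites at mutual sup-distance at least $18$ are all bad with probability at most $\varepsilon_0^k$. Then the probability that a given site lies in a connected set of at least $n$ sites, at least half of them bad, is at most $2^{-n}$.*

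*Proof.* At most $16^j$ connected sets of size $j$ contain the site, and each has $2^j$ subsets. Any $j/2$ sites include $j/648$ that are congruent modulo $18$. So the probability is at most $\sum_{j\ge n}(32\varepsilon_0^{1/648})^j$. ∎

Call the $\ell$-square with corner $x$ *good* if $P^{-,+}_{\Lambda_{8\ell}(x),Y}(E_\ell(x))\ge a$, where $E_\ell(x)$ is the translate of $E_\ell$. This depends only on $Y$ in $\Lambda_{8\ell}(x)$.

**Lemma 4.3.** *There is $s_0>0$ such that, if $s\ell^{7/4}\le s_0$, then under any planted law on $Q=\Lambda_{8\ell}$ the square with corner $0$ is good with probability at least $1-\varepsilon_0$.*

*Proof.* Let $\gamma$ be the law of $(\sqrt s\,g_x)_{x\in Q}$. Put $w_y(\sigma)=\exp(y\cdot\sigma-s|Q|/2)$, so that
$$\int\prod_{i=1}^kw_y(\sigma^i)\,d\gamma(y)=\exp\Big(s\sum_{i<j}\sigma^i\cdot\sigma^j\Big).\tag{5}$$
For an event $F$, let $Z_F(y)=E^{-,+}_{Q,0}[\mathbf 1_Fw_y(\sigma)w_y(\sigma')]$. Apply (5) with $k=2$ and $k=4$, together with Hölder's inequality and Lemma 3.3. This shows that $Z_F-P^{-,+}_{Q,0}(F)\to0$ in $L^2(\gamma)$ as $s\ell^{7/4}\to0$, uniformly in $F$.

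The probability $P^{-,+}_{Q,y}(E_\ell)$ is the ratio of $Z_{E_\ell}(y)$ to the same quantity for the sure event. By Lemma 3.2, the square is good with $\gamma$-probability tending to $1$.

Finally, the planted law of $Y$ has density $\mu^\xi_Q(w_y)$ with respect to $\gamma$. By (5) and Lemma 3.3, this density has $L^2(\gamma)$-norm at most $2$ when $s\ell^{7/4}$ is small. Cauchy–Schwarz concludes the proof. ∎

The next lemma is a weak form of the tortuosity bound of [AB]. We deduce it from (I5), in the spirit of [BJ].

**Lemma 4.4.** *Given $A,\varepsilon>0$, the following holds for all large powers of two $R$, all powers of two $\ell$, and $N=R\ell$. For every $\xi$, with $\mu^\xi_{\Lambda_{8N}}$-probability at least $1-\varepsilon$, every constant-sign path in $\Lambda_{2N}$ of sup-norm diameter at least $N$ meets at least $AR$ of the $\ell$-squares.*

*Proof.* Fix a small $b>0$. For $r\ge2/b$, call an $r$-square $S$ *flat* if $3S$ contains a constant-sign path of diameter at least $r/2$ that lies in a strip of width $br$.

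Such a path has two vertices at distance at least $r/2$. Round them to the grid $br\mathbb Z^2$, which leaves $Cb^{-4}$ possibilities. The path comes within $3br$ of every point of the segment joining the rounded points. So it crosses $c/b$ disjoint annuli $\Lambda_{2k}(z)\setminus\Lambda_k(z)$, with $k=\lceil4br\rceil$, placed along this segment. By (I2), given the spins outside $5S$, the square is flat with probability at most $Cb^{-4}(1-c)^{c/b}$. Fix $b$ so that this is at most $\varepsilon_0$.

A path as in the statement meets a connected set of at least $N/r$ of the $r$-squares. Apply Lemma 4.2 at every dyadic scale $r\in[2\ell/b,N/n_0]$. The total failure probability is at most $\sum_rC(N/r)^22^{-N/r}$, which is at most $\varepsilon$ for a suitable $n_0=n_0(\varepsilon)$. Off this event, every such path meets at least $N/(2r)$ non-flat $r$-squares at each of these scales.

Suppose the path meets $m$ of the $\ell$-squares, and let $T$ be the union of their boundaries. Then $T$ is connected and has length at most $4m\ell$. Let $S$ be a non-flat $r$-square met by the path. The path has a piece of diameter at least $r/2$ within distance $r/2+1$ of $S$. Every vertex of this piece is within $\ell/2$ of $T\cap3S$. Since $S$ is not flat and $\ell\le br/2$, we get $b_T(S)\ge b/2$. By (I5),
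$$Cm\ell\ge\sum_r\frac N{2r}\cdot\frac{b^2}4\cdot r\ge\frac{b^2}8N\big(\log_2R-C(\varepsilon)\big).$$
Hence $m\ge AR$ for large $R$. ∎

### 4.3 A finite-size estimate

From now on $s\le s_0$, and $\ell$ is the largest power of two with $s\ell^{7/4}\le s_0$. Thus $\ell\asymp s^{-4/7}$. Let $H_N$ be the event that $\omega^+$ joins $\Lambda_N$ to $\partial\Lambda_{8N}$.

**Proposition 4.5.** *Given $\varepsilon>0$, for all sufficiently large powers of two $R$ and $N=R\ell$, uniformly in $s$ and $\xi$,*
$$\mathbf E^\xi P^{+,\xi}_{\Lambda_{8N},Y}(H_N)\le\varepsilon,\tag{6}$$
$$\mathbf E^\xi P^{+,-}_{\Lambda_{128N},Y}(H_N)\le2\varepsilon.\tag{7}$$

*Proof of (6).* Sample $Y$ from the planted law, then the two copies from $P=P^{+,\xi}_{\Lambda_{8N},Y}$. Write $\mathbb E$ for the joint expectation. Let $\mathcal N$ be the number of good $\ell$-squares that meet both $\Lambda_{2N}$ and $\mathcal C$.

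For a good square $S$ with corner $x$ that meets $\Lambda_{2N}$, property (d) gives
$$P(S\cap\mathcal C\ne\emptyset,\ E_\ell(x))\ge a\,P(S\cap\mathcal C\ne\emptyset).$$
On the event on the left, a path from $S$ to the boundary meets the circuit of $E_\ell(x)$. Hence $|\mathcal C\cap\Lambda_{4\ell}(x)|\ge a\ell^{15/8}$. Each vertex lies in at most $81$ of the boxes $\Lambda_{4\ell}(x)$. By (b) and Lemma 4.1,
$$a^2\ell^{15/8}\,\mathbb E\mathcal N\le81\,\mathbb E|\mathcal C\cap\Lambda_{4N}|\le CN/\sqrt s\le CR\,\ell^{15/8}.$$
So $\mathbb E\mathcal N\le C_1R$ for an absolute constant $C_1$.

On $H_N$, the set $\mathcal C$ contains a path in $\Lambda_{2N}$ of sup-norm diameter at least $N$, and $\sigma'=-$ on this path. The pair $(\sigma',Y)$ is planted, so $\sigma'$ has the zero-field law $\mu^\xi_{\Lambda_{8N}}$. By Lemma 4.4, off an event of probability $\varepsilon/3$, the path meets at least $AR$ of the $\ell$-squares. By (P) and Lemmas 4.2 and 4.3, off a further event of probability $CR^22^{-R}$, at least half of the squares it meets are good. In that case $\mathcal N\ge AR/2$.

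By Markov's inequality, the left side of (6) is at most
$$\varepsilon/3+CR^22^{-R}+2C_1/A.$$
Choose $A=6C_1/\varepsilon$, and then $R$ large.

*Proof of (7).* Let $\Lambda=\Lambda_{128N}$. By (a), spin-flip symmetry and (6) at scale $16N$,
$$\mathbf E^\xi\|\mu^-_{\Lambda,Y}-\mu^\xi_{\Lambda,Y}\|_{\Lambda_{16N}}\le\varepsilon.$$
So the left side of (7) is at most $\varepsilon+\mathbf E^\xi P^{+,\xi}_{\Lambda,Y}(H_N)$.

In the last term, condition on both copies outside $\Lambda_{8N}$. By (d), the conditional probability is at most $P^{+,\xi'}_{\Lambda_{8N},Y}(H_N)$, where $\xi'=\sigma'|_{\partial\Lambda_{8N}}$. Since $(\sigma',Y)$ is planted, (P) and (6) bound the mean of this by $\varepsilon$. ∎

### 4.4 Exponential decay

Put $\pi_n(Y)=P^{+,-}_{\Lambda_{2n},Y}(\Lambda_n\leftrightarrow\partial\Lambda_{2n})$. We claim that
$$\mathbf E^\xi\pi_n(Y)\le C\exp(-cs^{4/7}n).\tag{8}$$

Fix $\varepsilon$ with $(2\varepsilon)^{1/258^2}\le1/8$, and fix $R$ as in Proposition 4.5. Then $N=R\ell\asymp s^{-4/7}$, and we may assume $n\ge1000N$.

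Take an $\omega^+$-path from $\Lambda_n$ to $\partial\Lambda_{2n}$. The $N$-squares it meets before leaving $\Lambda_{3n/2}$ contain a self-avoiding chain of $j=\lfloor n/(2N)\rfloor$ squares. There are at most $C(n/N)^24^j$ such chains. The translate of $H_N$ occurs at the corner $x$ of each square in the chain.

In a fixed chain, choose at least $j/258^2$ corners whose boxes $\Lambda_{128N}(x)$ are disjoint and non-adjacent. By (d), the probability given $Y$ that all the corresponding events occur is at most the product of their $P^{+,-}_{\Lambda_{128N}(x),Y}$-probabilities. By (P) and (7), this product has mean at most $8^{-j}$. Summing over chains proves (8).

Now take two copies in any domain containing $\Lambda_{2n}$, with any boundary conditions, and with a common field equal to $Y$ on $\Lambda_{2n}$. Applying (d) to each sign of cluster gives
$$P(\Lambda_n\leftrightarrow\partial\Lambda_{2n})\le2\pi_n(Y).\tag{9}$$
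Together with (a) and (8), this proves Theorem 3. ∎

## 5. Conditioning commutes with the scaling limit

Fix an open set $V\Subset\Omega$ and $t>0$. Let $W$ be an independent white noise, and put
$$X_{\delta,t}=\Phi_\delta+t^{-1/2}W,\qquad X_t=\Phi+t^{-1/2}W.$$
Let $\mathcal H_{\delta,t}$ and $\mathcal H_t$ be the $\sigma$-algebras generated by their restrictions to $V$.

Choose an orthonormal basis $(e_k)$ of $L^2(V)$ in $C_c^\infty(V)$. Given $\sigma$, the sequence $y_k=tX_{\delta,t}(e_k)$ has density $w_\infty(\sigma)$ with respect to $\gamma=N(0,t)^{\otimes\mathbb N}$, where
$$w_m(\sigma)=\exp\sum_{k\le m}\Big(y_k\Phi_\delta(e_k)-\frac t2\Phi_\delta(e_k)^2\Big).$$
The sum $\sum_k\Phi_\delta(e_k)^2=\delta^{-1/4}|V|$ does not depend on $\sigma$. So, given $\mathcal H_{\delta,t}$, the spins form an Ising model in the field
$$Y_x=t\delta^{-1/8}X_{\delta,t}\big(\mathbf 1_{V\cap\,\text{cell of }x}\big).$$
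On cells contained in $V$, this field has the form (2) with $s=t\delta^{7/4}$.

Let $\sigma,\sigma'$ be conditionally independent samples given $\mathcal H_{\delta,t}$, and draw their graph $\omega$ with mesh $\delta$. Each of $\sigma,\sigma'$ has the original Ising law.

**Lemma 5.1.** *For compact $K\subset V$ and $\varepsilon>0$,*
$$\lim_{t\to\infty}\limsup_{\delta\to0}\mathbb P(\text{some cluster of }\omega\text{ meets }K\text{ and has diameter}>\varepsilon)=0.$$

*Proof.* We may assume $\varepsilon<\operatorname{dist}(K,V^c)$. Let $n=\lfloor\varepsilon/(10\delta)\rfloor$. Cover the vertices within $\delta$ of $K$ by boxes $\Lambda_n(x)$ centred at such vertices, using a number of boxes bounded independently of $\delta$. A cluster as in the statement joins some $\Lambda_n(x)$ to $\partial\Lambda_{2n}(x)$. By (P), (8) and (9), each of these events has probability at most $C\exp(-ct^{4/7}\varepsilon)$. ∎

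Let $\mathcal H^m_{\delta,t}$ and $\mathcal H^m_t$ be generated by the observations against $e_1,\dots,e_m$ only.

**Lemma 5.2.** *For fixed $t$,*
$$\lim_{m\to\infty}\limsup_{\delta\to0}\sup_{|f|\le1}\mathbb E\big|\mathbb E[f\mid\mathcal H_{\delta,t}]-\mathbb E[f\mid\mathcal H^m_{\delta,t}]\big|=0,$$
*where $f$ ranges over all functions of the lattice spins.*

*Proof.* Let $Z^f_m(y)$ be the average of $f(\sigma)w_m(\sigma)$ over the Ising law. The conditional expectations are $Z^f_\infty/Z^1_\infty$ and $Z^f_m/Z^1_m$, and $y$ has law $Z^1_\infty\,d\gamma$. So the expectation in the lemma is at most
$$\|Z^f_\infty-Z^f_m\|_{L^1(\gamma)}+\|Z^1_\infty-Z^1_m\|_{L^1(\gamma)}.$$

Let $\tilde\sigma$ be an unconditionally independent copy of $\sigma$, and put $O_m=\sum_{k\le m}\Phi_\delta(e_k)\tilde\Phi_\delta(e_k)$. The sequence $Z^f_m$ is a $\gamma$-martingale, and $\|Z^f_m\|_2^2=\mathbb E[f(\sigma)f(\tilde\sigma)e^{tO_m}]$. Hence
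$$\|Z^f_\infty-Z^f_m\|_2^2\le\mathbb E|e^{tO_\infty}-e^{tO_m}|\le t\,\|O_\infty-O_m\|_2\,\|e^{tO_\infty}+e^{tO_m}\|_2.\tag{10}$$

For the first norm on the right,
$$\|O_\infty-O_m\|_2^2=\sum_{j,k>m}\langle G_\delta,e_j\otimes e_k\rangle^2.$$
This tends to $0$ as $\delta\to0$ and then $m\to\infty$, because $G_\delta$ converges in $L^2(V\times V)$.

It remains to bound the last norm in (10). The martingale property, with $f=1$ and $2t$ in place of $t$, gives $\mathbb Ee^{2tO_m}\le\mathbb Ee^{2tO_\infty}$. Also $O_\infty=\delta^{7/4}\sum_xa_x\sigma_x\tilde\sigma_x$, where $a_x$ is the fraction of the cell of $x$ that lies in $V$.

Tile the lattice by translates of $\Lambda_{\lfloor\rho/\delta\rfloor}$, and split the tiles into four classes of non-adjacent tiles. Take $\rho=\rho(t,V)$ small. By Lemma 3.3, the contribution of a tile to $8tO_\infty$ has exponential moment at most $2$, given both configurations outside the tile. The Markov property within each class, and Hölder's inequality across classes, give $\mathbb Ee^{2tO_\infty}\le2^k$, where $k$ is the number of tiles meeting $V$. This is bounded as $\delta\to0$. ∎

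**Proposition 5.3.** *Let $f_{1,\delta},f_{2,\delta}$ be uniformly bounded functions of the spins. Suppose $(f_{1,\delta},f_{2,\delta},\Phi_\delta)\to(f_1,f_2,\Phi)$ in finite-dimensional law along a sequence $\delta\to0$. Then*
$$\lim_{\delta\to0}\mathbb E|\operatorname{Cov}(f_{1,\delta},f_{2,\delta}\mid\mathcal H_{\delta,t})|=\mathbb E|\operatorname{Cov}(f_1,f_2\mid\mathcal H_t)|,\tag{11}$$
$$\lim_{t\to\infty}\mathbb E|\operatorname{Cov}(f_1,f_2\mid\mathcal H_t)|=\mathbb E|\operatorname{Cov}(f_1,f_2\mid\mathcal F(V))|.\tag{12}$$

*Proof.* Fix $m$, and suppress $\delta$ from the notation. Conditioning on the first $m$ observations, the mean absolute covariance is
$$\int\big|Z_m^{f_1f_2}-Z_m^{f_1}Z_m^{f_2}/Z^1_m\big|\,d\gamma.$$
For fixed $y$, the weight $w_m$ is a bounded continuous function of $\Phi_\delta(e_1),\dots,\Phi_\delta(e_m)$. So each $Z_m$ converges pointwise to its continuum analogue. The integrand is at most $CZ^1_m$, and $Z^1_m$ converges in $L^1(\gamma)$ by Scheffé's lemma. Thus (11) holds with $\mathcal H^m_{\delta,t}$ and $\mathcal H^m_t$. Now let $m\to\infty$, using Lemma 5.2 on the left and martingale convergence on the right.

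For (12), let $f$ be one of $f_1,f_2,f_1f_2$, and put $\bar f=\mathbb E[f\mid\mathcal F(V)]$. Since $W$ is independent of $(f,\Phi)$, we have $\mathbb E[f\mid\mathcal H_t]=\mathbb E[\bar f\mid\mathcal H_t]$. By (I6), the variables $\Phi(e_k)$ generate $\mathcal F(V)$, and $X_t(e_k)\to\Phi(e_k)$. So the $L^2$-distance from $\bar f$ to the $\mathcal H_t$-measurable variables tends to $0$. Therefore $\mathbb E[f\mid\mathcal H_t]\to\bar f$ in $L^2$, which gives (12). ∎

**Proof of Corollary 4.** By density, assume that $f$ is a continuous function of finitely many $\Phi(\varphi)$ with $\varphi\in C_c^\infty((-r,r)^2)$. Let $f_\delta$ be the same function of $\Phi_\delta$. Let $V=(-3r,3r)^2$, let $V'\supset V$ be bounded and open, and put $n=\lceil r/\delta\rceil$.

Given the observations in $V$, or those in $V'$, the law of the spins in $\Lambda_{2n}$ is a mixture of the same measures $\mu^\zeta_{\Lambda_{2n},Y}$. By Theorem 3, the two conditional expectations of $f_\delta$ have mean square difference at most $C\exp(-ct^{4/7}r)$. This mean square difference equals the difference of the two mean conditional variances, so it passes to the limit by (11). Finally let $V'\uparrow\mathbb C$. ∎

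## 6. Proof of Theorem 1

We first prove (1). Let $A_1\subset U$ and $A_2\subset\Omega\setminus\overline U$ be the compact sets on which the two functions depend. Choose simply connected open sets $\Omega_j\Subset\Omega_{j+1}$ that exhaust $\Omega$, with $A_1\cup A_2\subset\Omega_1$. Let
$$p_j=\limsup_{\delta\to0}\mathbb P(\text{a path of }-\text{ spins starts in }A_1\text{ and leaves }\Omega_j).$$

Then $p_j\to0$. In the plane this follows from (I2). In a Jordan domain, such a path is surrounded by a loop of $\Gamma_\delta$ that has diameter at least $\operatorname{dist}(A_1,\Omega_1^c)$ and is not contained in $\Omega_j$. The claim then follows from (I7).

Apply Section 5 with observations in $V_j=V\cap\Omega_{j+1}$. A path of $\omega$ from $A_1$ to $A_2$ falls into one of two cases.

- It leaves $\Omega_j$. It is a path of $-$ spins in $\sigma$ or in $\sigma'$, so this case has probability at most $2p_j+o(1)$.
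- It stays in $\Omega_j$. It then meets the compact set $\partial U\cap\overline{\Omega_j}\subset V_j$, and has diameter at least $\operatorname{dist}(A_1,A_2)$. By Lemma 5.1, this case has vanishing probability as $\delta\to0$ and then $t\to\infty$.

By (c) and Proposition 5.3,
$$\mathbb E|\operatorname{Cov}(f_1,f_2\mid\mathcal F(V_j))|\le4p_j.$$
The $\sigma$-algebras $\mathcal F(V_j)$ increase to $\mathcal F(V)$, so letting $j\to\infty$ proves (1).

Now take $f_1,f_2$ to be bounded continuous functions of finitely many field averages. By (1), $\mathcal F(U)$ and $\mathcal F(\Omega\setminus\overline U)$ are conditionally independent given $\mathcal F(V)$. This remains true after adjoining $\mathcal F(V)$ to both. By a partition of unity,
$$\mathcal F(U)\vee\mathcal F(V)=\mathcal F(U\cup V)\supset\mathcal F(\overline U),$$
and likewise $\mathcal F(\Omega\setminus\overline U)\vee\mathcal F(V)\supset\mathcal F(\Omega\setminus U)$. Hence, for bounded $u$ and $v$ measurable with respect to $\mathcal F(\overline U)$ and $\mathcal F(\Omega\setminus U)$,
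$$\mathbb E[uv\mid\mathcal F(V)]=\mathbb E[u\mid\mathcal F(V)]\,\mathbb E[v\mid\mathcal F(V)].$$

As $V$ decreases along the directed set of open neighbourhoods of $\partial U$, these conditional expectations form a decreasing net of orthogonal projections in $L^2$. Such a net converges strongly to the projection onto the intersection of the ranges, which is $\mathbb E[\,\cdot\mid\mathcal F(\partial U)]$. So the identity holds with $\mathcal F(\partial U)$ in place of $\mathcal F(V)$. ∎

## 7. Proof of Theorem 2

We turn $\sigma$ into $\sigma'$ by swapping clusters in one small square at a time. Every intermediate configuration is a critical Ising configuration. A swap can reconnect large loops only at a four-arm point, and such points are too rare because $21/8>2$.

### 7.1 Local observables

Let $\alpha$ be an oriented polygonal path, and let $0<3\rho<\operatorname{diam}\alpha$. Suppose that the closed $2\rho$-neighbourhood $K$ of $\alpha$ lies in $U$. Define
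$$F(\Gamma)=F_{\alpha,\rho}(\Gamma)=\min\Big(\rho,\ \inf\{d(\alpha,\alpha'):\alpha'\text{ an oriented arc of a loop of }\Gamma\}\Big).$$
An arc within $\rho$ of $\alpha$ has diameter larger than $\rho$. It follows that $F$ is $1$-Lipschitz for $d_{\mathcal X}$. For small $\delta$, the value $F(\Gamma_\delta)$ depends only on the spins in $K$.

A non-constant path in $U$ is an arc of $\Gamma$ if and only if $F_{\alpha_k,\rho}(\Gamma)\to0$, for small $\rho$ and polygonal paths $\alpha_k$ converging to it. So the countably many $F_{\alpha,\rho}$ with rational data encode the arcs of $\Gamma$ in $U$. The precise meaning of Theorem 2 is that each of them is $\mathcal F(U)$-measurable.

For $U=\Omega$, these continuous functions separate collections of disjoint simple loops in $\Omega$. Such collections form a Borel subset of a Polish space (see [BH, Lemma 5]). By the Lusin–Souslin theorem, the functions therefore generate $\sigma(\Gamma)$.

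### 7.2 Reconnection needs four arms

A spin configuration defines a permutation of its interface edges, sending each edge to the next one on its loop. For $Z\subset\mathbb C$, let $\Pi_Z$ be the induced first-return permutation on the interface edges whose midpoints lie outside $Z$. If $Z\subset Z'$, then $\Pi_Z$ determines $\Pi_{Z'}$.

Fix $z\in K$, a small $\eta>0$, and $\varepsilon<\eta/100$. Put $B=B(z,\eta/4)$. Call an interface edge $e$ outside $B$ *deep* if the arc from $e$ to $\Pi_B(e)$ meets $B(z,3\varepsilon)$. Let $T_\delta(z)$ be the event that there are at least two deep edges.

**Lemma 7.1.** *Let $\delta<\varepsilon/10$. Suppose that two configurations agree outside $B(z,2\varepsilon)$, and that the first is not in $T_\delta(z)$. Then they have the same $\Pi_B$.*

*Proof.* The two permutations act on the same finite set. They agree at every edge that is not deep for the first configuration. Two permutations that agree except possibly at one point are equal. ∎

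**Lemma 7.2.** $\displaystyle\limsup_{\delta\to0}\mathbb P(T_\delta(z))\le C(\varepsilon/\eta)^{5/2}$.

*Proof.* Let $\mathcal A=\{w:4\varepsilon\le\|w-z\|_\infty\le\eta/8\}$. Let $T$ be the event that $\Gamma$ has four disjoint arcs crossing $\mathcal A$. Along any sequence $\delta\to0$, couple the models so that $\Gamma_\delta\to\Gamma$ almost surely.

On $T_\delta(z)$, the loops of $\Gamma_\delta$ make four crossings of $\mathcal A$. Any two of these crossings on the same loop are separated, in both directions, by arcs of diameter at least $\varepsilon/2$. The limiting loops are simple and disjoint. So if $T_\delta(z)$ occurs for infinitely many $\delta$, then $T$ occurs. Thus $\limsup\mathbb P(T_\delta(z))\le\mathbb P(T)$.

On $T$, choose four disjoint crossings that touch $\partial\mathcal A$ only at their endpoints. By (I7), off an event of probability $o(1)$, each is within $o(1)$ of an arc of a leftmost loop and of an arc of a rightmost loop. It is therefore within $o(1)$ of both a $+$ path and a $-$ path. Choosing the signs alternately in cyclic order gives four alternating arms across $\mathcal A$, shrunk by $o(1)$. By (I8) and (3), $\mathbb P(T)\le C(\varepsilon/\eta)^{5/2}$. ∎

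### 7.3 Swapping one square at a time

Choose an open $V$ with $K\subset V\Subset U$, and let $\sigma,\sigma',\omega$ be as in Section 5. Take $\eta$ much smaller than $\operatorname{dist}(K,V^c)$, and take $\varepsilon<\eta/100$ with $\eta/\varepsilon$ an integer.

Tile the plane by squares of side $\eta$, and give them four colours according to the parities of their coordinates. Subdivide them into squares of side $\varepsilon$. List the small squares that meet $K$ as $S_1,\dots,S_m$, one colour after another. Let $z_i$ be the centre of $S_i$. Then $m\le C_K\varepsilon^{-2}$. Each $z_i$ is within $\varepsilon$ of $K$, and Section 7.2 applies to it unchanged.

Let $\sigma^i$ be obtained from $\sigma$ by swapping all clusters of $\omega$ that meet $S_1\cup\dots\cup S_i$. This set of clusters is a function of $(D,\omega)$. By Lemma 3.1, *every $\sigma^i$ has the original Ising law*. Also $\sigma^0=\sigma$, and $\sigma^m=\sigma'$ on $K$.

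Let $\mathcal G$ be the event that all swapped clusters have diameter at most $\varepsilon$, and that $\sigma^{i-1}\notin T_\delta(z_i)$ for every $i$. By Lemmas 5.1 and 7.2,
$$\limsup_{t\to\infty}\limsup_{\delta\to0}\mathbb P(\mathcal G^c)\le C_K\,\varepsilon^{1/2}\eta^{-5/2}.\tag{13}$$

On $\mathcal G$, the configurations $\sigma^{i-1}$ and $\sigma^i$ agree outside $B(z_i,2\varepsilon)$. Fix a colour, and let $Z$ be the union of the balls $B(z_i,\eta/4)$ of that colour. By Lemma 7.1, $\Pi_Z$ does not change during the steps of that colour.

The set $Z$ is contained in a union of sets of diameter less than $2\eta$, at mutual distance at least $\eta/2$. Match the loops before and after these steps through the cycles of $\Pi_Z$. For small $\delta$, matched loops are within distance $3\eta$, and unmatched loops have diameter at most $3\eta$. So $F$ changes by at most $3\eta$ for each colour. Consequently, on $\mathcal G$,
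$$|F(\Gamma_\delta(\sigma))-F(\Gamma_\delta(\sigma'))|\le12\eta.$$

Since $\sigma$ and $\sigma'$ are conditionally independent with the same conditional law,
$$\mathbb E\operatorname{Var}(F(\Gamma_\delta)\mid\mathcal H_{\delta,t})\le(12\eta)^2+\rho^2\,\mathbb P(\mathcal G^c).$$
Apply Proposition 5.3 with $f_{1,\delta}=f_{2,\delta}=F(\Gamma_\delta)$, and use (13). This gives
$$\mathbb E\operatorname{Var}(F(\Gamma)\mid\mathcal F(V))\le(12\eta)^2+C_K\,\rho^2\varepsilon^{1/2}\eta^{-5/2}.$$
Let $\varepsilon\to0$ and then $\eta\to0$. The conditional variance vanishes, so $F(\Gamma)$ is measurable with respect to $\mathcal F(V)\subset\mathcal F(U)$. ∎

**A remaining question.** As in Nelson's definition, Theorem 1 conditions on the germ of $\Phi$ along $\partial U$. I do not know whether, for smooth $\partial U$, the trace of $\Phi$ on the curve suffices.
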